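\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\pair}[1]{\langle #1\rangle}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{On the Sylvester conjecture for binary cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sylvester's conjecture, now a theorem, concerns the primes which are values of $x^3+y^3$ at rational points. We extend it to other binary cubic forms. A primitive integral form of discriminant $\Delta\neq0$ represents a positive proportion of the primes over $\BQ$ if it is reducible, or if neither $\Delta$ nor $-3\Delta$ is a square. For the remaining forms, one fixed extra prime factor suffices. For every nonzero integer $m$, the number $mp$ is a sum of two rational cubes for more than $61\%$ of the primes $p$ for which the root number predicts this, and likewise for $mp^2$. The method also gives the Hasse principle for diagonal cubic forms in five or more variables.
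\end{abstract}
\maketitle

\section{Introduction}

Call a rational number $n\ne0$ a \emph{cube sum} if $n=x^3+y^3$ with $x,y\in\BQ^\times$. This holds whenever the elliptic curve $E_n:x^3+y^3=n$ has positive rank. For a prime $p\equiv4,7,8\pmod 9$, the root numbers $\epsilon(E_p)$ and $\epsilon(E_{p^2})$ are $-1$ \cite{BS}, and the Sylvester conjecture asserts that $p$ and $p^2$ are cube sums. Dasgupta and Voight \cite{DV} proved the classes $4$ and $7$ when $3$ is not a cube modulo $p$. The first general theorem on the class $8$ was obtained in \cite{Yin}.

\begin{thm}[Yin]\label{yin}
If $p\equiv8\pmod9$ is prime and $x^9-24x^6+3x^3+1-9(\sqrt[3]3-1)x^2(x^3+1)^2$ has no root in $\BF_p$, then $p$ or $p^2$ is a cube sum.
\end{thm}

The conjecture has since been settled, by Yin for the classes $4,7$ and by Burungale and Tian for the class $8$; see \cite{BT}. It also follows from the classical first descent and the following converse theorem.

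\begin{thm}[\cite{OAI}]\label{converse}
Let $E/\BQ$ be an elliptic curve whose $3^\infty$-Selmer group has $\BZ_3$-corank one. Then $E(\BQ)$ has rank one and $\Sha(E/\BQ)$ is finite.
\end{thm}

We use this recent result as an input, and only for curves of $j$-invariant $0$. The converse for CM curves is also the subject of the earlier preprints \cite{Kriz} and \cite{FW}.

In this paper we ask which primes, and which squares of primes, are rational values of an arbitrary binary cubic form $f$. Some forms $(x^3+y^3)/m$ have been treated with Heegner points, such as $m=2$ in \cite{Satge} and $m=3$ in \cite{SSY}. Heath-Brown and Moroz \cite{HBM} found infinitely many prime values of irreducible forms at integer points, but such values have density zero among the primes.

Theorem \ref{converse} and the first descent do not answer the question, for two reasons. The Selmer groups attached to $f$ can be arbitrarily large, while twisting by one prime changes their dimensions by a bounded amount. Moreover, for irreducible $f$ we need a point on one particular curve of genus one, and a point on its Jacobian is not enough.

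By a \emph{Chebotarev set} we mean the set of primes, up to finitely many, whose Frobenius elements lie in a given nonempty union of conjugacy classes in the Galois group of a finite extension of $\BQ$. Such a set has positive density. Our first result extends Theorem \ref{yin} to every multiplier $m$. By \cite{BS}, for $p\nmid 3m$ and $j=1,2$ the sign $\epsilon(E_{mp^j})$ depends only on $p$ modulo $9$, and it is $-1$ on three of the six classes.

\begin{thm}\label{cubes}
Let $m$ be a nonzero integer.
\begin{enumerate}
\item Let $j\in\{1,2\}$. In each class modulo $9$ on which $\epsilon(E_{mp^j})=-1$, the number $mp^j$ is a cube sum for all $p$ in a Chebotarev set of relative density at least
\[
\frac32\prod_{i\geq1}(1-3^{1-2i})^2=0.612\ldots.
\]
\item There is a Chebotarev set of primes $p$ for which $mp$ and $mp^2$ are both cube sums.
\end{enumerate}
For $m=1$, these sets can be taken to contain every prime $p\equiv8\pmod 9$.
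\end{thm}

Our main theorem treats general forms.

\begin{thm}\label{main}
Let $f\in\BZ[x,y]$ be a binary cubic form with coprime coefficients and discriminant $\Delta\neq0$, and let $j\in\{1,2\}$.
\begin{enumerate}
\item Suppose that $f$ is reducible, or that neither $\Delta$ nor $-3\Delta$ is a square. Then
\[f(x,y)=p^j\]
has a rational solution for all $p$ in a Chebotarev set.
\item For every other $f$ there is an integer $q$, equal to $1$ or to a prime, such that $f(x,y)=qp^j$ has a rational solution for all $p$ in a Chebotarev set.
\end{enumerate}
\end{thm}

For example, every prime $p\equiv4\pmod 9$ which is inert in $\BQ(\sqrt{-23})$ is a rational value of $x^3-xy^2-y^3$. In general, congruence conditions are not enough (Remark \ref{nonabelian}). Two points remain open here: we expect that $q=1$ is always possible in Theorem \ref{main}(2), and the BSD conjecture predicts density $1$ in Theorem \ref{cubes}(1).

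Applying the argument to two forms at once gives the following.

\begin{thm}\label{hasse}
Let $n\geq5$ and let $c_1,\dots,c_n$ be nonzero integers. If $c_1x_1^3+\dots+c_nx_n^3$ has a nontrivial zero over every $\BQ_\ell$, then it has a nontrivial zero over $\BQ$.
\end{thm}

For $n\geq7$ this is Baker's theorem \cite{Baker}. Swinnerton-Dyer \cite{SD} obtained the case of five variables assuming the finiteness of Tate--Shafarevich groups over quadratic fields, which Theorem \ref{converse} does not provide. We follow his plan of finding a common value of two binary forms, but we stay over $\BQ$.

The proofs rest on a second descent. We first choose the splitting behaviour of $p$ so that the two $3$-isogeny Selmer groups have suitable parities and, apart from torsion, consist of classes independent of $p$. The Cassels--Tate pairings on these classes are governed by the Frobenius of $p$ in a fixed field, and multiplying the Frobenius by commutators changes them at will. We can therefore make the class of $f$ span the radical, and then Theorem \ref{converse} forces it to come from a rational point. Prescribing the pairing by auxiliary primes goes back to Cassels \cite{Cassels}. For quadratic twists the idea was developed by Smith \cite{Smith}, and applied to rational points by Harpaz \cite{Harpaz} and Morgan \cite{Morgan}. Koymans and Smith \cite{KS} study the pairing statistically for cubic twists by all integers.

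Section 2 recalls the descent and gives a criterion for solubility. Section 3 describes the effect of one prime on the Selmer groups, and Section 4 its effect on the pairings. Theorems \ref{cubes} and \ref{main} are proved in Section 5, and Theorem \ref{hasse} in Section 6. Section 7 works out two examples.

\section{Descent by $3$-isogeny}

Fix $k\in\BQ^\times$. For $t\neq0$ put
\[J_t:y^2=x^3+kt^2,\qquad J'_t:y^2=x^3-27kt^2,\]
and let $\phi:J_t\to J'_t$ and $\phi':J'_t\to J_t$ be the usual dual $3$-isogenies. These are the twists of the objects with $t=1$ by a Kummer cocycle $\kappa_t$ of $t$, with values in the group of automorphisms $\mu_3$. The kernels $M=J_t[\phi]$ and $M'=J'_t[\phi']$ are the fixed points of $\mu_3$, so they do not depend on $t$. We identify
\[M=\BF_3(\chi),\qquad M'=\BF_3(\chi'),\]
where $\chi$ and $\chi'$ are the characters of $\BQ(\sqrt k)$ and $\BQ(\sqrt{-3k})$. Note that $\chi\ne\chi'$. The Weil pairing gives $M'\simeq\Hom(M,\mu_3)$. For a place $v$ of $\BQ$ write
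\[h_v=\dim M(\BQ_v),\qquad h'_v=\dim M'(\BQ_v),\qquad e=\dim M(\BQ)+\dim M'(\BQ)\in\{0,1\}.\]
All dimensions are over $\BF_3$.

Let $W_v(t)\subset H^1(\BQ_v,M)$ and $W'_v(t)\subset H^1(\BQ_v,M')$ be the Kummer images of $J'_t(\BQ_v)$ and $J_t(\BQ_v)$. They depend only on the class of $t$ in $\BQ_v^\times/\BQ_v^{\times3}$, and they are exact annihilators of each other under local duality. At a prime $v\neq3$ of good reduction they are the unramified subgroups. They define the Selmer groups $\Sel_\phi(J_t)$ and $\Sel_{\phi'}(J'_t)$.

More generally, let $A\subset H^1(\BQ,M)$ be defined by local conditions $W_v$, almost all unramified, and let $B\subset H^1(\BQ,M')$ be defined by their annihilators. The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} says that
\begin{equation}\label{GW}
\dim A-\dim B=\dim M(\BQ)-\dim M'(\BQ)+\sum_v(\dim W_v-h_v).
\end{equation}

\begin{lem}\label{local}
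Let $\ell\nmid6$ be a prime with $\ord_\ell(kt^2)\equiv2$ or $4\pmod 6$. Then $\dim W_\ell(t)=h'_\ell$ and $\dim W'_\ell(t)=h_\ell$, and neither group contains a nonzero unramified class.
\end{lem}
\begin{proof}
The curve $J_t$ is a ramified cubic twist of a curve with good reduction at $\ell$. So the inertia invariants of $J_t[3^\infty]$ are $M$, and $J_t(\BQ_\ell)$ is the product of $M(\BQ_\ell)$ and a uniquely $3$-divisible group. The same holds for $J'_t$. Hence $J'_t(\BQ_\ell)/\phi J_t(\BQ_\ell)\simeq M'(\BQ_\ell)$. The preimages under $\phi$ of a nonzero point of $M'$ lie in $J_t[3]\setminus M$, so none of them is fixed by inertia, and the Kummer class of the point is ramified. The argument for $W'_\ell(t)$ is symmetric.
\end{proof}

Now let $f$ be a binary cubic form of discriminant $\Delta\neq0$, and take $k=16\Delta$. It is classical that the plane cubic
\[C_t:\ f(x,y)=tz^3\]
has Jacobian $J_t$; see for example \cite{BES}. The group $\mu_3$ acts on $C_t$ through $z$. Its three fixed points are the roots of $f$, and they form a torsor under $M$ which does not depend on $t$. Let $a_f\in H^1(\BQ,M)$ be its class. Then $a_f$ maps to the class of $C_t$ in $H^1(\BQ,J_t)$. So for $F=\BQ$ or $\BQ_v$,
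\begin{equation}\label{soluble}
C_t(F)\neq\emptyset\iff a_f\text{ lies in the Kummer image of }J'_t(F).
\end{equation}
If $f$ is irreducible, then $a_f\neq0$ and every rational point of $C_t$ has $z\neq0$. If $f$ is reducible, then $C_t\simeq J_t$, and $f$ represents $t$ as soon as $J_t$ has positive rank.

The Cassels--Tate pairings of $J_t$ and $J'_t$ induce alternating $\BF_3$-valued pairings on $\Sel_\phi(J_t)$ and on $\Sel_{\phi'}(J'_t)$. Let $R$ and $R'$ be their radicals. They contain the Kummer images of the rational points.

\begin{prop}\label{criterion}
Let $s$ be the corank of the $3^\infty$-Selmer group of $J_t$. Then
\[s+e\equiv\dim\Sel_\phi(J_t)+\dim\Sel_{\phi'}(J'_t)\pmod 2.\]
If $\dim R+\dim R'=1+e$, then $J_t(\BQ)$ has rank one, and $R$ and $R'$ are exactly the Kummer images of $J'_t(\BQ)$ and $J_t(\BQ)$.
\end{prop}
\begin{proof}
Let $r$ be the rank. Since $\phi'\phi=3$, the two Kummer images have total dimension $r+e$. Let $D,D'$ be the maximal divisible subgroups of $\Sha(J_t)[3^\infty]$ and $\Sha(J'_t)[3^\infty]$, and let $X,X'$ be the finite quotients by them. The maps $\phi:D\to D'$ and $\phi':D'\to D$ are onto. Therefore $\dim D[\phi]+\dim D'[\phi']=s-r$, and
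\[\dim\Sel_\phi(J_t)+\dim\Sel_{\phi'}(J'_t)=s+e+\dim X[\phi]+\dim X'[\phi'].\]
The Cassels--Tate pairings on $X$ and $X'$ are alternating and nondegenerate, and $\phi,\phi'$ are adjoint. So
\[\#X[\phi]/\#X'[\phi']=\#X[\phi]/\#(X'/\phi X)=\#X/\#X'\]
is a square. This proves the congruence.

The Selmer classes mapping into $D$ and $D'$ lie in the radicals, so $s+e\leq\dim R+\dim R'$. The two sides have the same parity, because alternating forms have even rank. If the right side is $1+e$, then $s=1$, and $r=1$ by Theorem \ref{converse}. The last assertion follows by comparing dimensions.
\end{proof}

\section{Twisting by a prime}

Let $S$ be a finite set of primes containing $2$, $3$ and all $\ell$ with $\ord_\ell k\neq0$. Fix $j\in\{1,2\}$ and $\tau=(\tau_\ell)\in\prod_{\ell\in S}\BQ_\ell^\times$. For a prime $p\notin S$ put
\[t=t_0p^j,\qquad t_0=\prod_{\ell\in S}\ell^{\ord_\ell\tau_\ell}.\]
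We call $p$ \emph{admissible} if $t/\tau_\ell$ is a cube in $\BQ_\ell$ for every $\ell\in S$. Let $F_S$ be the compositum of the cyclic cubic fields unramified outside $S$. As $\Gal(F_S/\BQ)\simeq\prod_{\ell\in S}\BZ_\ell^\times/\BZ_\ell^{\times3}$, admissibility means that the Frobenius of $p$ in $F_S$ is one prescribed element. Automorphisms of larger fields extending this element are also called admissible.

Let $A\subset H^1(\BQ,M)$ be the group of classes which are unramified outside $S$ and lie in $W_\ell(\tau_\ell)$ for $\ell\in S$. Define $B\subset H^1(\BQ,M')$ in the same way with $W'_\ell(\tau_\ell)$. These finite groups do not depend on $p$. For admissible $p$, the groups
\[A_p=\Sel_\phi(J_t),\qquad B_p=\Sel_{\phi'}(J'_t)\]
differ from $A$ and $B$ only in the condition at $p$. Let $A^0\subset A$ and $B^0\subset B$ be the subgroups of classes which are trivial at $p$. If $\sigma$ is a Frobenius element at $p$, then
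\begin{equation}\label{strict}
A^0=\begin{cases}A,&\chi(\sigma)=-1,\\ \{u\in A:u(\sigma)=0\},&\chi(\sigma)=1,\end{cases}
\end{equation}
and similarly for $B^0$ with $\chi'$.

\begin{lem}\label{compare}
Let $p$ be admissible.
\begin{enumerate}
\item $A^0$ has codimension at most one in $A_p$, and $A_p=A^0$ if $h'_p=0$ or $B^0\neq B$. Likewise $B^0$ has codimension at most one in $B_p$, and $B_p=B^0$ if $h_p=0$ or $A^0\neq A$.
\item $\dim A_p-\dim B_p=\dim A-\dim B+h'_p-h_p$.
\item If $M\simeq\mu_3$, then $A_p=A^0\oplus\pair\theta$ for some nonzero $\theta\in R$, and $B^0=B$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $A^0$ is the kernel of $A_p\to W_p(t)$, and the target has dimension $h'_p\leq1$ by Lemma \ref{local}. Suppose that $b\in B$ is nontrivial at $p$. Then $b$ spans the unramified part of $H^1(\BQ_p,M')$. Any $u\in A_p$ is orthogonal to $b$ at all places other than $p$, hence at $p$ by global reciprocity. So $u$ is unramified at $p$, and it is trivial there by Lemma \ref{local}. This and the symmetric argument prove (1). Part (2) follows from (\ref{GW}).

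In (3) we have $M'(\BQ)=M'$. Let $\theta$ be the Kummer class of a nonzero point of $M'$. It lies in $R$, and it is ramified at $p$ by the proof of Lemma \ref{local}. Both assertions now follow from (1).
\end{proof}

Put $L=\BQ(\sqrt k,\sqrt{-3})$. Classes in $A$ and $B$ restrict to homomorphisms $G_L\to\BF_3$.

\begin{lem}\label{independent}
Consider the natural maps from $G_L$ to $\Hom(A,\BF_3)$, $\Hom(B,\BF_3)$ and $\Gal(F_S/\BQ)$. The first two are jointly surjective. If $\chi\neq1$, so are the first and third. If $\chi,\chi'\neq1$, so are all three. This remains true for arbitrary finite subgroups $A\subset H^1(\BQ,M)$ and $B\subset H^1(\BQ,M')$.
\end{lem}
\begin{proof}
Since $3\nmid[L:\BQ]$, restriction embeds $A$, $B$ and $\Hom(\Gal(F_S/\BQ),\BF_3)$ in $\Hom(G_L,\BF_3)$. The images lie in the eigenspaces of $\Gal(L/\BQ)$ for $\chi$, $\chi'$ and $1$. Distinct eigenspaces are linearly independent.
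\end{proof}

\section{Variation of the Cassels--Tate pairing}

We keep $k$, $S$ and $\tau$ fixed, and write $[x,y]=x^{-1}y^{-1}xy$.

\begin{prop}\label{variation}
Every sufficiently large finite Galois extension $N/\BQ$ containing $LF_S$ has the following properties.
\begin{enumerate}
\item Let $p$ be admissible and unramified in $N$, and let $\sigma\in\Gal(N/\BQ)$ be a Frobenius element at $p$. Then $A^0$, $B^0$ and the Cassels--Tate pairings on them depend only on $\sigma$ and $j$.
\item Let $x,y\in\Gal(N/L)$. Replacing $\sigma$ by $\sigma[x,y]$ leaves $A^0$ and $B^0$ unchanged, and adds to each of the two pairings the form
\[(u,v)\longmapsto\pm j\,\bigl(u(x)v(y)-u(y)v(x)\bigr).\]
The signs do not depend on $\sigma$, $x$, $y$ or $j$.
\end{enumerate}
\end{prop}
\begin{proof}
By symmetry it suffices to treat $A$. Represent each of its elements by a fixed cocycle, and let $u,v$ be two of these cocycles.

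We first show that $u\cup v=0$ in $H^2(\BQ,M\otimes M)=H^2(\BQ,\BF_3)$. By Poitou--Tate duality this group injects into the product of its localizations, since a rational number which is everywhere locally a cube is a cube. At $\ell\notin S$ the cup product vanishes because both classes are unramified. Let $\ell\in S$. The group $H^2(\BQ_\ell,\BF_3)$ is zero unless $\mu_3\subset\BQ_\ell$. In that case $J_{\tau_\ell}\simeq J'_{\tau_\ell}$ over $\BQ_\ell$, and both isogenies are multiplication by $\sqrt{-3}$ up to automorphisms. So $W_\ell(\tau_\ell)$ is identified with its own annihilator, and again $u\cup v=0$. We may therefore choose a continuous function $\gamma:G_\BQ\to\BF_3$ with $d\gamma=u\cup v$, that is,
\begin{equation}\label{gamma}
\gamma(gh)=\gamma(g)+\gamma(h)-\chi(g)u(g)v(h).
\end{equation}

Next we recall the cochain formula for the pairing; see \cite[\S1]{McC} or \cite{MS}. It uses the sequence
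\[0\longrightarrow M'\longrightarrow J'_t[3]\stackrel{\phi'}{\longrightarrow}M\longrightarrow0.\]
Write $d_t$ for the differential on cochains with values in $J'_t[3]$, and suppose that $u,v\in\Sel_\phi(J_t)$. Lift $u$ to a cochain $\tilde u$ with values in $J'_t[3]$. Then $d_t\tilde u$ takes values in $M'$. As $H^3(\BQ,\mu_3)=0$, we can write $d_t\tilde u\cup v=d\varepsilon_t$. At each prime $\ell$, lift $u$ to a local cocycle $\tilde u_\ell$ whose class comes from $J'_t(\BQ_\ell)$. Then, up to a fixed sign,
\begin{equation}\label{CT}
\pair{u,v}=\sum_\ell\inv_\ell\bigl((\tilde u-\tilde u_\ell)\cup v-\varepsilon_t\bigr)\in\tfrac13\BZ/\BZ=\BF_3.
\end{equation}

We make these choices uniformly in $t$. The module $J'_t[3]$ is the group $J'_1[3]$ with the Galois action multiplied by $\kappa_t$. The rule $\zeta\otimes\phi'(P)\mapsto[\zeta]P-P$ defines an isomorphism $\mu_3\otimes M\simeq M'$, and with this identification
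\[d_t\tilde u=d_1\tilde u+\kappa_t\cup u.\]
Normalize the sign of the Weil pairing so that $\mu_3\otimes M\otimes M\to M'\otimes M\to\mu_3$ is the identity. Fix $\tilde u$, and fix $\varepsilon$ with $d\varepsilon=d_1\tilde u\cup v$. Then we can take $\varepsilon_t=\varepsilon-\kappa_t\cup\gamma$, and the term of (\ref{CT}) at $\ell$ is the invariant of
\begin{equation}\label{term}
(\tilde u-\tilde u_\ell)\cup v-\varepsilon+\kappa_t\cup\gamma.
\end{equation}
This invariant does not depend on the choice of $\tilde u_\ell$, since two choices differ by a cocycle with class in $W'_\ell(t)$. It depends on $t$ only through its class in $\BQ_\ell^\times/\BQ_\ell^{\times3}$. Indeed, if $\kappa_t$ is changed locally by $d\zeta$ with $\zeta\in\mu_3$, we can replace $\tilde u_\ell$ by $\tilde u_\ell-\zeta\cup u$, and then (\ref{term}) changes by $d(\zeta\cup\gamma)$.

Choose a finite Galois extension $N_0\supset LF_S(J'_1[3])$ of $\BQ$ through which the cochains $u,\tilde u,\varepsilon,\gamma$ factor, for all the finitely many pairs $u,v$. Let $S_1$ be the union of $S$ and the set of primes ramified in $N_0$. Let $N$ contain $N_0$ and the roots of unity of order $\prod_{\ell\in S_1}\ell^2$.

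Now take $p$ and $\sigma$ as in (1). By (\ref{strict}), $\sigma$ determines $A^0$. Let $u,v\in A^0$. For $\ell\notin S_1\cup\{p\}$, the cocycle (\ref{term}) is inflated from the unramified quotient, so its invariant is zero. The sum of the terms with $\ell\in S_1$ depends only on $j$ and on the action of $\sigma$ on the roots of unity in $N$. Call this sum $c(u,v)$.

It remains to compute the term at $p$. Put $w=u(\sigma)\in M$. Then $u=dw$ on the decomposition group at $p$: if $\chi(\sigma)=1$ then $w=0$, and otherwise $(\sigma-1)w=-2w=w$. Lift $w$ to $\tilde w\in J'_1[3]$ and take $\tilde u_p=d_t\tilde w=d_1\tilde w+\kappa_t\cup w$. Then (\ref{term}) becomes
\[\bigl((\tilde u-d_1\tilde w)\cup v-\varepsilon\bigr)+\kappa_t\cup(\gamma-w\cup v).\]
The first summand is an unramified $2$-cocycle, so it has invariant zero. In the second, $\gamma-w\cup v$ is an unramified homomorphism to $\BF_3$, and $\ord_pt=j$. Local class field theory gives
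\begin{equation}\label{formula}
\pair{u,v}=c(u,v)\pm j\bigl(\gamma(\sigma)-u(\sigma)v(\sigma)\bigr),
\end{equation}
with a sign depending only on conventions. This proves (1).

Let $z=[x,y]$ with $x,y\in\Gal(N/L)$. Then $z$ fixes $L$ and every abelian subfield of $N$, and $u(z)=0$ for all $u\in A$. So $\sigma z$ is admissible and gives the same $A^0$, $c(u,v)$, $u(\sigma)$ and $v(\sigma)$. By (\ref{gamma}), $\gamma(gz)=\gamma(g)+\gamma(z)$ for all $g$. Taking $g=yx$ gives
\[\gamma(z)=\gamma(xy)-\gamma(yx)=u(y)v(x)-u(x)v(y).\]Taking $g=\sigma$ and using (\ref{formula}) gives (2).
\end{proof}

\begin{coro}\label{equi}
Let $Z$ be the commutator subgroup of $\Gal(N/L)$. As $\sigma$ runs through an admissible coset of $Z$, the groups $A^0$ and $B^0$ are constant, and every pair of alternating forms on $A^0$ and $B^0$ occurs equally often as the pair of Cassels--Tate pairings.
\end{coro}
\begin{proof}
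By Proposition \ref{variation}, the change from $\sigma$ to $\sigma z$ defines a homomorphism from $Z$ to the group of pairs of alternating forms. By Lemma \ref{independent}, we can choose $x$ and $y$ to induce arbitrary linear forms on one of $A,B$, and zero on the other. So this homomorphism is onto.
\end{proof}

We end the section with some linear algebra. Call an alternating form over $\BF_3$ \emph{maximal} if its radical has dimension at most one. Let $\rho(n)$ be the proportion of maximal forms among the alternating forms on $\BF_3^n$.

\begin{lem}\label{linear}
\begin{enumerate}
\item We have $\rho(2n)=\prod_{i=1}^n(1-3^{1-2i})$, and $\rho(2n-1)=\frac32\rho(2n)$ for $n\geq1$.
\item Every alternating form is a sum of two maximal forms, and hence also a difference of two.
\item Let $V$ have even dimension, and let $I\subset V$ have codimension at least $c$. An alternating form on $I$ whose radical has dimension $c$ extends to a nondegenerate alternating form on $V$. In particular, a maximal form on any subspace of $V$ extends in this way.
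\end{enumerate}
\end{lem}
\begin{proof}
A form in dimension $2n$ is nondegenerate if and only if its first row is nonzero and the orthogonal complement of a resulting hyperbolic plane is nondegenerate. This gives the first formula. It is also nondegenerate if and only if its restriction to a fixed hyperplane is maximal and a fixed vector outside the hyperplane pairs nontrivially with the radical of that restriction. This gives the second.

For (2), put the form in block diagonal shape with blocks of size $2$ and at most one block of size $1$. Then use that every element of $\BF_3$ is a sum of two nonzero elements. For (3), pair a basis of the radical with $c$ new basis vectors, and group the remaining new vectors into hyperbolic planes.
\end{proof}

\section{Existence of rational points}

\begin{proof}[Proof of Theorem \ref{cubes}]
Take $k=-432m^2$, so that $J_t\simeq E_{mt}$, $M\simeq\mu_3$ and $e=1$. Let $S$ be the set of primes dividing $6m$. Partition the primes $p\notin S$ according to $p$ modulo $3$ and the class $\tau$ of $p^j$ in $\prod_{\ell\in S}\BZ_\ell^\times/\BZ_\ell^{\times3}$. This refines the partition modulo $9$, so for (1) we may work in one part, with $t=p^j$. Put $\alpha=\dim A$ and $\beta=\dim B$. We have $\epsilon(J_t)=(-1)^s$ by the parity theorem \cite{DD}. By Proposition \ref{criterion} and Lemma \ref{compare}(2), the sign is therefore $-1$ exactly in the following two cases.

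\emph{Case 1: $p\equiv2\pmod 3$ and $\alpha+\beta$ is odd.} Here $h_p=0$, so $A_p=A\oplus\pair\theta$ and $B_p=B$. If the pairings on $A$ and $B$ are maximal, then $\dim R+\dim R'=2$, and $J_t$ has rank one by Proposition \ref{criterion}. By Corollary \ref{equi} and the Chebotarev theorem, this happens with relative density $\rho(\alpha)\rho(\beta)$.

\emph{Case 2: $p\equiv1\pmod3$ and $\alpha+\beta$ is even.} By Lemma \ref{independent}, $A^0=A$ with relative density $3^{-\alpha}$. Suppose that the pairings on $A^0$ and on $B^0=B$ are maximal.

If $A^0\neq A$, then $\dim A^0=\alpha-1$ and $B_p=B$, so $\dim R+\dim R'=2$. If $A^0=A$ and $\alpha$ is even, then $R=\pair\theta$. In this situation $\dim B_p=\beta+1$ by Lemma \ref{compare}(2), and $B$ is a nondegenerate hyperplane of $B_p$, so $\dim R'=1$. Either way $J_t$ has rank one. We discard the primes with $A^0=A$ when $\alpha$ is odd. The primes obtained have relative density $\rho(\beta)$ times
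\[\begin{cases}(1-3^{-\alpha})\rho(\alpha-1),&\alpha\text{ odd},\\ (1-3^{-\alpha})\rho(\alpha-1)+3^{-\alpha}\rho(\alpha),&\alpha\text{ even},\end{cases}\]
where the first summand is absent if $\alpha=0$. By Lemma \ref{linear}(1), both expressions equal $\rho(\alpha+1)$.

In each case the density is a product $\rho(n_1)\rho(n_2)$ with $n_1+n_2$ odd. Lemma \ref{linear}(1) now gives the bound in (1).

For (2), take all $\tau_\ell=1$. Then admissibility is the same condition for $j=1$ and $j=2$, and the groups $A,B,A^0,B^0$ are the same. Choose an admissible $\sigma$ belonging to Case 1 or Case 2 according to the parity of $\alpha+\beta$. In Case 2 with $\alpha$ odd, require also that $A^0\neq A$.

Let $b_1,b_2$ be the pairings on $A^0$ for $j=1,2$. By Proposition \ref{variation}, replacing $\sigma$ by $\sigma z$ with $z\in Z$ turns them into $b_1+b$ and $b_2+2b=b_2-b$. By Corollary \ref{equi}, $b$ can be any alternating form. Applying Lemma \ref{linear}(2) to $b_1+b_2$, we can make both pairings maximal. The same can be done independently on $B^0$. Then $E_{mp}$ and $E_{mp^2}$ both have rank one for all primes $p$ with Frobenius $\sigma z$.

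The assertion for $m=1$ is checked in Section \ref{examples}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $k=16\Delta$, and let $S$ be the set of primes dividing $6\Delta$. For each $\ell\in S$ there is a unit $\tau_\ell\in\BZ_\ell^\times$ with $C_{\tau_\ell}(\BQ_\ell)\neq\emptyset$. Indeed, $f$ takes a unit value on $\BZ_\ell^2$ unless $\ell=2$ and $f\equiv xy(x+y)\pmod 2$, and in that case $f$ has a root over $\BQ_2$. Fix such a $\tau$. The class $a_f$ is unramified outside $S$, so $a_f\in A$ by (\ref{soluble}).

\emph{Step 1: neither $\Delta$ nor $-3\Delta$ is a square.} Here $e=0$ and $[L:\BQ]=4$. Let $a$ be any nonzero element of $A$. We claim that, for a Chebotarev set of primes $p$, the curve $J_{p^j}$ has rank one and $a$ lies in the Kummer image of $J'_{p^j}(\BQ)$.

First choose $\sigma\in\Gal(N/\BQ)$ such that
\[\chi(\sigma)=1\iff\dim A\text{ is even},\qquad\chi'(\sigma)=1\iff\dim B\text{ is odd}.\]
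By Lemma \ref{independent}, we can multiply $\sigma$ by an element of $\Gal(N/L)$ so that it becomes admissible and satisfies the following conditions.
\begin{itemize}
\item If $\dim A$ is even, the linear form $u\mapsto u(\sigma)$ on $A$ is nonzero and kills $a$. This is possible because $\dim A\geq2$.
\item If $\dim B$ is odd, the linear form $u\mapsto u(\sigma)$ on $B$ is nonzero.
\end{itemize}
By (\ref{strict}), $A^0$ has odd dimension and contains $a$, while $B^0$ has even dimension. Moreover $h'_p=0$ or $B^0\neq B$, and $h_p=0$ or $A^0\neq A$. So $A_p=A^0$ and $B_p=B^0$ by Lemma \ref{compare}(1).

By Corollary \ref{equi}, we can change $\sigma$ within its coset of $Z$ so that the pairing on $A^0$ has radical $\pair a$ and the pairing on $B^0$ is nondegenerate. Proposition \ref{criterion} proves the claim.

If $f$ is irreducible, take $a=a_f$ and apply (\ref{soluble}). If $f$ is reducible, we only need rank one. The claim provides this when $A\neq0$, and also when $B\neq0$, after interchanging $J$ and $J'$. If $A=B=0$, take any admissible $p\equiv2\pmod3$. Then $h'_p-h_p=\pm1$, so $\dim A_p+\dim B_p=1$ by Lemma \ref{compare}, and Proposition \ref{criterion} applies again.

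\emph{Step 2: $\Delta$ or $-3\Delta$ is a square, and $f$ is reducible.} There is a nonzero integer $m$ such that $J_t$ is isogenous to $E_{mt}$ for all $t$. So the result follows from Theorem \ref{cubes}.

\emph{Step 3: $\Delta$ or $-3\Delta$ is a square, and $f$ is irreducible.} Interchanging $J$ and $J'$ if necessary, assume that $M\simeq\mu_3$. Then $e=1$, and $a=a_f$ is a nonzero element of $A$ or of $B$. Consider the condition
\begin{equation}\label{parity}
\dim B\text{ is even if }a\in A,\quad\text{and odd if }a\in B.
\end{equation}
If it holds, put $q=1$.

If it fails, there is a nonzero linear form on $B$, which we can take to kill $a$ when $a\in B$. As $B$ consists of characters of $\Gal(F_S/\BQ)$, this form is evaluation at the Frobenius of some prime $q\notin S$ with $q\equiv2\pmod 3$. Add $q$ to $S$, with $\tau_q=q$. By Lemma \ref{local}, $W'_q(q)=0$, and so $W_q(q)=H^1(\BQ_q,M)$. Thus the new group $A$ contains the old one, and the new group $B$ is the kernel of our linear form. Now $a$ still lies in $A$ or $B$, and (\ref{parity}) holds. In both cases $t=qp^j$.

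We want $A^0$ to have odd dimension and contain $a$ if $a\in A$, and to have even dimension if $a\in B$. If $\dim A$ already has this parity, choose an admissible $\sigma$ with $\chi(\sigma)=-1$. Otherwise use Lemma \ref{independent} to choose an admissible $\sigma$ with $\chi(\sigma)=1$, such that $u\mapsto u(\sigma)$ is nonzero on $A$ and kills $a$ when $a\in A$.

In either case Lemma \ref{compare} gives $A_p=A^0\oplus\pair\theta$ and $B_p=B^0=B$. Of the two spaces $A^0$ and $B$, the one containing $a$ has odd dimension and the other has even dimension. By Corollary \ref{equi}, we can make the radical of the former equal to $\pair a$ and that of the latter zero. Then $\dim R+\dim R'=2$. By Proposition \ref{criterion} and (\ref{soluble}), $f$ represents $qp^j$.
\end{proof}

\begin{remark}\label{nonabelian}
In Step 1, suppose that $f$ is irreducible and $\dim A\geq3$. Then $\dim A^0\geq3$, so the same coset of $Z$ also contains elements for which $a_f\notin R$. For the corresponding primes, $C_{p^j}$ has points everywhere locally but no rational point. Since $N$ may contain any given cyclotomic field, the primes for which $f$ represents $p^j$ are then not described by congruences.
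\end{remark}

\begin{remark}
When (\ref{parity}) fails, the only way to change the parity of $\dim B_p$ without an auxiliary prime is through a class ramified at $p$. Proposition \ref{variation} does not compute pairings with such a class. This is why we do not obtain $q=1$ in general.
\end{remark}

\section{Application to diagonal cubic forms}

\begin{proof}[Proof of Theorem \ref{hasse}]
Put $f=c_1x^3+c_2y^3$. We may assume that $f$ is irreducible, since otherwise it has a rational zero. Let $S_0$ be the set of primes dividing $6c_1\cdots c_n$.

\emph{Step 1: reduction to two binary forms.} The hypersurface is smooth, so its $\BQ_\ell$-points are Zariski dense. For each $\ell\in S_0$, choose a zero $(x_i)\in\BZ_\ell^n$ for which
\[\tau_\ell=f(x_1,x_2)\neq0,\qquad c^{(\ell)}=\sum_{i\geq4}c_ix_i^3\neq0.\]
Choose distinct primes $q_1,\dots,q_4\notin S_0$ congruent to $2$ modulo $3$. Every unit modulo $q_i^2$ is a cube. By the Chinese remainder theorem there are integers $u_4,\dots,u_n$ such that $c=\sum_{i\geq4}c_iu_i^3$ satisfies
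\[c/c^{(\ell)}\in\BQ_\ell^{\times3}\quad(\ell\in S_0),\qquad\ord_{q_i}c=1\quad(1\leq i\leq4).\]
The form $g=c_3z^3+cw^3$ is irreducible, and it represents $\tau_\ell$ over $\BQ_\ell$ for $\ell\in S_0$. It suffices to find $t\in\BQ^\times$ represented by both $f$ and $g$, because $(x,y,-z,-u_4w,\dots,-u_nw)$ is then a nontrivial zero.

The Jacobians attached to $f$ and $g$ are $E_{c_1c_2t}$ and $E_{c_3ct}$. For both we identify $M=\mu_3$, so that $H^1(\BQ,M)=\BQ^\times/\BQ^{\times3}$ and $a_g=(c/c_3)^{\pm1}$. We mark the groups of Section 3 by subscripts $f$ and $g$.

\emph{Step 2: choice of $S$ and $\tau$.} Let $S'$ be the union of $S_0$ and the primes dividing $c$. For $\ell\in S'\setminus S_0$ put $\tau_\ell=c_3$. This is a value of $g$, and the curve $f=c_3z^3$ has a $\BQ_\ell$-point because it has good reduction. At $q_1$ we may instead take $\tau_{q_1}=c$, since $f$ has a root over $\BQ_{q_1}$.

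Let $T$ be a finite set of primes $q\equiv2\pmod3$ outside $S'$ whose Frobenius elements generate $\Gal(F_{S'}/\BQ)$. Put $S=S'\cup T$, and $\tau_q=q$ for $q\in T$. Both forms have roots over these fields $\BQ_q$. Hence $a_f\in A_f$ and $a_g\in A_g$.

At an odd prime $q\equiv2\pmod3$, the group $H^1(\BQ_q,\mu_3)$ has dimension one and contains no nonzero unramified class. By Lemma \ref{local}, the condition $W_q$ is therefore zero if the Jacobian has good reduction, and is the whole group otherwise. In particular $W'_q=0$ for $q\in T$. A cubic character which is unramified outside $S$ and locally trivial on $T$ is trivial. So $B_f=B_g=0$, and this remains true if the conditions at the $q_i$ are changed in any way. Formula (\ref{GW}) now has three consequences.
\begin{itemize}
\item Changing $\tau_{q_1}$ from $c_3$ to $c$ raises $\dim A_f$ by one and leaves $A_g$ unchanged.
\item Adding a prime to $T$ raises both $\dim A_f$ and $\dim A_g$ by one.
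\item The classes of $A_g$ which are trivial at $q_2,q_3,q_4$ form a subspace of codimension three.
\end{itemize}
By the first two, we can arrange that $\dim A_f$ and $\dim A_g$ are both odd. Put $I=A_f\cap A_g$. All classes of $A_f$ are trivial at $q_2,q_3,q_4$, and $a_g$ is not. By the third consequence, $I$ embeds in $A_g/\pair{a_g}$ with codimension at least two.

\emph{Step 3: choice of the last prime.} Take $j=1$ and $t=t_0p$, with $p\equiv2\pmod 3$ admissible. For each of the two forms, Lemma \ref{compare} gives $A^0=A$, $A_p=A\oplus\pair\theta$ and $B_p=0$.

Take one field $N$ for both forms in Proposition \ref{variation}. Let $\sigma$ be the Frobenius of such a prime, and let $b_f,b_g$ be the resulting pairings on $A_f,A_g$. After changing the sign of the pairing for $g$ if necessary, the signs in Proposition \ref{variation}(2) agree. By Lemma \ref{independent} for the group $A_f+A_g$, multiplying $\sigma$ by a suitable element of $Z$ adds to $b_f$ and $b_g$ the restrictions of any given alternating form on $A_f+A_g$. So we can realize every pair $(b'_f,b'_g)$ of alternating forms such that
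\[b'_f|_I-b'_g|_I=\delta,\qquad\text{where }\delta=b_f|_I-b_g|_I.\]

Let $I_0=I$ if $a_f\notin I$, and otherwise let $I_0$ be a complement of $\pair{a_f}$ in $I$. By Lemma \ref{linear}(2), $\delta|_{I_0}=b_1-b_2$ with $b_1$ and $b_2$ maximal. Lemma \ref{linear}(3), applied to $A_f/\pair{a_f}$, extends $b_1$ to a form $b'_f$ on $A_f$ with radical $\pair{a_f}$.

The form $b'_f|_I-\delta$ restricts to $b_2$ on $I_0$, so its radical has dimension at most two. Lemma \ref{linear}(3), applied to $A_g/\pair{a_g}$, extends it to a form $b'_g$ on $A_g$ with radical $\pair{a_g}$.

Choose $p$ realizing $(b'_f,b'_g)$. By Proposition \ref{criterion} and (\ref{soluble}), both $f$ and $g$ represent $t_0p$.
\end{proof}

\section{Two examples}\label{examples}

Both examples use one local fact: for the curve $y^2=x^3+16$ over $\BQ_3$, whose isogeny has kernel $\BZ/3\BZ$, the local condition is the whole two-dimensional group $H^1(\BQ_3,\BZ/3\BZ)$. To see this, consider
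\[f_1=x^3-3xy^2+y^3,\qquad f_2=x^3-xy^2-y^3,\]
of discriminants $81$ and $-23$. We have $f_1(-1,1)=3$ and $f_2(2,1)=5$, and both $81\cdot3^2$ and $-23\cdot5^2$ are sixth powers in $\BQ_3$. By (\ref{soluble}), the classes of $f_1$ and $f_2$ lie in the local condition. They are independent, since $f_1$ defines a ramified cubic extension of $\BQ_3$ and $f_2$ defines the unramified one.

First let $f=x^3+y^3$, $S=\{2,3\}$ and $\tau=(1,1)$. The curve $J'_1$ is isomorphic to $y^2=x^3+16$ and has good reduction at $2$. By the local fact, $W'_3$ is everything and $W_3=0$. Hence $A=0$, and $B$ is spanned by a cubic character of conductor $9$. Every prime $p\equiv8\pmod9$ is admissible for $j=1,2$ and falls under Case 1 of the proof of Theorem \ref{cubes}, with $(\alpha,\beta)=(0,1)$. Alternating forms in dimensions $0$ and $1$ are always maximal, so no further condition on $p$ arises. This completes the proof of Theorem \ref{cubes}, and shows that it contains the known fact that both $p$ and $p^2$ are cube sums.

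Next let $f=f_2$, $S=\{2,3,23\}$ and $(\tau_2,\tau_3,\tau_{23})=(1,5,1)$, so that $a_f\in A$. The conditions at $2$ are unramified, the local cohomology at $23$ vanishes, $W_3$ is everything, and $W'_3=0$. Since $\BQ(\sqrt{69})$ has class number one, $B=0$. Then (\ref{GW}) gives $\dim A=1$, so $A=\pair{a_f}$.

A prime $p\equiv4\pmod9$ is admissible for $j=1$. If it is also inert in $\BQ(\sqrt{-23})$, then $h_p=h'_p=0$, so $A_p=\pair{a_f}$ and $B_p=0$. By Proposition \ref{criterion}, the equation
\[x^3-xy^2-y^3=p\]
has a rational solution for every such prime. The first few are $67$, $157$, $229$, $283$ and $337$. For instance, $f(15,11)=229$ and $f(7,-1)=337$.

\end{document}
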